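# Construction of symplectic field theory at the chain level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the symplectic field theory of a closed contact manifold, in all genera and over $\mathbb Q$, as a differential Weyl algebra which is well defined up to isomorphism. Ishikawa constructed truncated Hamiltonians and proved that certain limits of their cohomology groups are invariants. From his truncated counts we obtain one Hamiltonian for each contact form, and one homotopy class of potentials for each exact cobordism. We then prove that the algebras of any two contact forms become isomorphic after countably many cancelling pairs of variables are added. Finitely many pairs do not suffice in general. The same results hold for rational SFT and for the contact homology algebra.

## 1 Introduction

This paper concerns the chain complexes of symplectic field theory (SFT). Eliashberg, Givental and Hofer [EGH] proposed to attach to a contact form a Weyl algebra with an odd element $\mathcal H$, which counts holomorphic curves in the symplectization and satisfies $\mathcal H\circ\mathcal H=0$. They predicted that different choices are related by quasi-isomorphisms.

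Contact homology, the part of the theory with genus zero and one positive end, was constructed by Pardon [Pa] and by Bao and Honda [BH]. Pardon's differential algebra is well defined up to quasi-isomorphism; see Chaidez [Cha]. Moreno and Zhou [MZ] defined the genus zero operations with several positive ends, without claiming invariance of the full structure. Chanda and Hirschi [ChH] constructed a flow category in genus zero.

All genera were treated by Ishikawa [Is]. His main theorem provides three invariants $H^*_{\rm SFT}$, $H^*_{\rm RSFT}$ and $H^*_{\rm CH}$. Since only finitely many moduli spaces are perturbed at a time, his Hamiltonians are truncated. His invariants are iterated limits of cohomology groups of finite-dimensional real complexes, and no complex underlying these limits is constructed.

We show that the differential algebras themselves exist and are invariants. Let $(Y,\xi)$ be a closed cooriented contact manifold and let $\overline K^0$ be a sequence of $r\ge0$ homogeneous classes in $H_*(Y;\mathbb Q)$. Put $\Lambda=\mathbb Q[[t_1,\dots,t_r,\hbar]]$, where $t_i$ has the parity of the codimension of the $i$-th class.

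For a set $V$ of variables $q_v$, let $\mathcal W(V)$ be the Weyl algebra of formal series in $p_v=\hbar\,\partial/\partial q_v$ with coefficients in $\Lambda[V]$. Put
$$\mathcal P(V)=\mathcal W(V)/\hbar,\qquad \mathcal A(V)=\Lambda[V]/\hbar .$$
A Hamiltonian defines differentials on these three algebras, which are the algebras of SFT, rational SFT and contact homology. A *cancelling pair* consists of two new $q$-variables $x,y$ with differential $x\mapsto y$, together with their $p$-variables.

For a Bott–Morse contact form $\lambda$, let $V_\lambda$ be a basis of $H^*_c(\overline P,\overline P^{\rm bad};\mathcal S^D\otimes\mathbb Q)$, homogeneous for period and parity. Here, as in [Is], $\overline P$ is the space of periodic orbits, $\overline P^{\rm bad}$ is the set of bad orbits and $\mathcal S^D$ is the orientation system. If $\lambda$ is nondegenerate, $V_\lambda$ is the set of good orbits.

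**Theorem 1.1.** *Let $(Y,\xi,\overline K^0)$ be as above.*

1. *For each Bott–Morse contact form $\lambda$ there is an odd element $\mathcal H_\lambda\in\hbar^{-1}\mathcal W(V_\lambda)$ with $\mathcal H_\lambda\circ\mathcal H_\lambda=0$. To any prescribed order, every sufficiently fine truncated differential of* [Is] *is conjugate to that of $\mathcal H_\lambda$ with cancelling pairs added. No pairs are needed if $\lambda$ is nondegenerate. Up to a conjugation preserving the action filtration, $\mathcal H_\lambda$ depends only on $(Y,\lambda,\overline K^0)$.*

2. *Add countably infinitely many cancelling pairs of each parity. The resulting topological differential $\Lambda$-algebra $\mathcal W$, differential Poisson algebra $\mathcal P$ and differential algebra $\mathcal A$ depend, up to isomorphism, only on $(Y,\xi,\overline K^0)$.*

3. *With real coefficients, the groups of* [Is] *are*
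$$H^*_{\rm SFT}=\varprojlim_N H^*(\mathcal W/N),\qquad H^*_{\rm RSFT}=\varprojlim_N H^*(\mathcal P/N),\qquad H^*_{\rm CH}=H^*(\mathcal A),$$
*where $N$ runs over the open subcomplexes.*

Statement (2) is false with finitely many pairs, already for the standard $S^3$ (Example 7.1). The theory is also functorial without truncation.

**Theorem 1.2.** *Each exact cobordism $X$ with cycles (see Section 6.1) determines a potential $\mathcal F_X$ with rational coefficients such that $\mathcal H_{\lambda^-}\circ e^{\mathcal F_X}=e^{\mathcal F_X}\circ\mathcal H_{\lambda^+}$. Up to filtered homotopy, it is the unique potential which agrees to every order with the homotopy class constructed in* [Is]. *Its homotopy class is invariant under exact deformations and is compatible with identities and composition.*

Theorem 1.1 implies the invariance of $H^*(\mathcal W)$ and $H^*(\mathcal P)$ themselves, with all their Massey products and higher brackets. It applies equally to the Weyl algebra of [EGH], which is the $(t,\hbar)$-adic completion of $\mathcal W$. It also supplies the complex on which Latschev and Wendl [LW] define algebraic torsion (Corollary 7.2).

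Our analytic input is the truncated theory of [Is]. We state it as Theorem 6.1 and do not reprove it. Everything else is algebraic and is proved below. We do not treat non-exact cobordisms, and we do not claim that the isomorphism in (2) respects the action filtrations.

There are two difficulties. The first is the passage to the limit. Lifting homotopies order by order, as Fukaya, Oh, Ohta and Ono do in [FOOO, Section 7.2], produces untruncated series. It does not show that two series which are homotopic to every order are homotopic, and we need this for the composition law. The second is that a potential between two contact forms is far from invertible. Even if its classical part is invertible, its formal inverse need not preserve $\Lambda[V]$.

We handle both with a mapping cylinder, in which a homotopy of potentials becomes the action of a pro-unipotent group. This gives the limit, and descent from $\mathbb R$ to $\mathbb Q$, by arguments familiar from rational homotopy theory [Su] (compare [Em]). It also shows that homotopic embeddings of Weyl algebras are stably conjugate. We can then adapt Mazur's argument for the stable equivalence of manifolds [Ma].

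Stabilization by cancelling pairs goes back to Chekanov [Che] in the Legendrian setting; see also Ng [Ng]. The operator formalism is that of [EGH], [CL] and [CFL].

Section 2 sets up the algebra and Section 3 treats cancelling pairs. Section 4 deals with homotopies and the limit, and Section 5 proves the stable isomorphism theorem. We construct the Hamiltonians and potentials in Section 6, and prove their independence of choices in Section 7.

## 2 Weyl algebras and exponential maps

Everything is $\mathbb Z/2$-graded and obeys the Koszul sign rule. Coefficients are rational unless we say otherwise. The definitions make equal sense over $\mathbb R$, and paths are always allowed to be real. Let $\mathfrak m\subset\Lambda$ be the maximal ideal.

### 2.1 Symbols

Let $V$ be a countable set of homogeneous variables. We write $\langle V\rangle$ for their linear span and $\Lambda[V]$ for the free supercommutative $\Lambda$-algebra on them. A $\Lambda$-linear map $\psi:\Lambda[V]\to\Lambda[V']$ has a unique expansion
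$$\psi(f)=\sum_J\psi_J\,\hbar^{-|J|}(p^Jf)|_{q=0},\qquad \psi_J\in\Lambda[V'].$$
The coefficient $\psi_J$ is a nonzero rational multiple of $\psi(q^J)$. We identify $\psi$ with its *symbol* $\sum\psi_J\hbar^{-|J|}p^J$.

We write $\psi*\psi'$ for the supercommutative product of symbols and $\psi\psi'$ for composition. The exponential for $*$ is written $e^F$, and that for composition is written $\exp Z$. The identity map has symbol $e^{\hbar^{-1}\sum q_vp_v}$.

Let $\mathcal D(V,V')$ be the space of series $\sum f_Jp^J$ with $f_J\in\Lambda[V']$, and put
$$\mathfrak g(V,V')=\{\hbar^{-1}f\ ;\ f\in\mathcal D(V,V'),\ f|_{p=0}=0\}.$$
A map $\varphi$ is *exponential* if $\varphi=e^F$ for an even $F\in\mathfrak g(V,V')$. In this case we put
$$M_\varphi=\mathcal D(V,V')*\varphi,\qquad T_\varphi=\mathfrak g(V,V')*\varphi=\{\hbar^{-1}m\ ;\ m\in M_\varphi,\ m(1)=0\}.$$
For $f\in\mathcal D(V,V)$, the map $f*{\rm id}$ is the normally ordered differential operator $f(q,p)$. Thus $M_{\rm id}=\mathcal W(V)$. Since $[\mathcal W,\mathcal W]\subset\hbar\mathcal W$, the space $T_{\rm id}$ is a Lie superalgebra.

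**Lemma 2.1.** *Let $\varphi$ and $\psi$ be composable exponential maps. Then $\psi\varphi$ is exponential, $M_\psi M_\varphi\subset M_{\psi\varphi}$, and $\psi T_\varphi+T_\psi\varphi\subset T_{\psi\varphi}$.*

*Proof.* Write $\varphi=e^F$ and $\psi=e^{F'}$, and let $q',p'$ be the intermediate variables. To compose $f'*\psi$ with $f*\varphi$, we let $p'$ act as $\hbar\,\partial/\partial q'$ and then set $q'=0$.

By the Leibniz rule the result is a sum over bipartite graphs. The upper vertices are monomials of $F$ and one marked monomial of $f$. The lower vertices are monomials of $F'$ and one marked monomial of $f'$. The edges match the $q'$ with the $p'$, and each edge contributes $\hbar$.

The coefficient of a given $p^J$ is a finite sum. Indeed, each unmarked upper vertex uses a factor of $p^J$. This leaves finitely many possibilities for the upper vertices and the edges, and each unmarked lower vertex uses an edge.

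The sum factors as $g*e^G$. Here $G$ is the sum over connected unmarked graphs, and $g$ is the sum over graphs in which every component is marked. A connected graph with $m$ vertices has at least $m-1$ edges, and each unmarked vertex contributes at worst $\hbar^{-1}$. Hence $g$ and $\hbar G$ lie in $\mathcal D$. An unmarked component contains an upper vertex, so $G\in\mathfrak g$. This proves the first two claims. The third follows from the second description of $T$. ∎

We give $\mathcal W(V)$ the topology of pointwise convergence on the discrete module $\Lambda[V]$. If $u$ and $u^{-1}$ are exponential, Lemma 2.1 shows that $f\mapsto ufu^{-1}$ is an isomorphism of topological Weyl algebras. Modulo $\hbar$ it is a Poisson isomorphism. Moreover $u$ itself is an algebra isomorphism modulo $\hbar$, because $\log u$ is then linear in $p/\hbar$.

Tensor products of exponential maps are exponential. A map is exponential as soon as its restrictions to all finite subsets of $V$ are.

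### 2.2 Action and truncation

An *action* is a function $a:V\to(0,\infty)$ with finite sublevel sets. We extend it additively to monomials, and write $\Lambda[V]^{\le L}$ for the $\Lambda$-span of the monomials of action at most $L$. A map is *filtered* if it preserves these submodules. Equivalently, its symbol contains only terms $q^Ip^J$ with $a(I)\le a(J)$.

For $n\ge1$ put $E_n(V)=\Lambda[V]^{\le n}/\mathfrak m^n$. We write $\psi\equiv_n\psi'$ if two filtered maps agree on $E_n(V)$. This means that $\psi_J\equiv\psi'_J$ modulo $\mathfrak m^n$ whenever $a(J)\le n$, so the relation is compatible with both products.

The classes form a finite-dimensional vector space ${\rm Hom}_n$. The space of filtered maps is $\varprojlim{\rm Hom}_n$, and the filtered part of $\mathfrak g$ is the limit of its images $\mathfrak g_n$. Elements of $\mathfrak g_n$ are nilpotent for $*$. Therefore the classes of filtered exponential maps form a smooth closed subvariety ${\rm Exp}_n\subset{\rm Hom}_n$. Its tangent space at $\varphi$ is the image of the even filtered part of $T_\varphi$. A filtered map is exponential if all its classes lie in ${\rm Exp}_n$.

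Choose $\mu$ with $\mu a(v)\ge2$ for all variables under consideration. The *weight* of a monomial $t^\alpha\hbar^gq^Ip^J$ is
$$|\alpha|+2g+|I|+|J|+\mu\,(a(J)-a(I)).$$
For $J=\emptyset$ this grades $E_n(V)$. In general it is the degree of the corresponding operator, so it is additive for both products.

A filtered monomial of $\mathfrak g$ has $g\ge-1$ and $J\neq\emptyset$. Its weight is therefore positive, unless it is $\hbar^{-1}q_wp_v$ with $a(w)=a(v)$, which has weight zero.

Thus, for a filtered map $\psi=e^F$ or $\psi=G*\varphi\in T_\varphi$, the weight zero part of $F$ or $G$ is an action-preserving linear map $\ell(\psi):\langle V\rangle\to\langle V'\rangle$. We call it the *leading part* of $\psi$. The vector $\ell(\psi)q_v$ is the component of $\psi(q_v)$ with the same weight as $q_v$. In particular, leading parts multiply under composition.

**Lemma 2.2.**

1. *A filtered exponential map with bijective leading part has a filtered exponential inverse.*
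2. *Let $L$ be an even linear operator on filtered maps, defined over $\mathbb Q$, which induces a nilpotent operator on each ${\rm Hom}_n$. Suppose that $L\varphi\in T_\varphi$ for every real filtered exponential map $\varphi$. Then $\exp(\tau L)$ preserves filtered exponential maps.*

*Proof.* (1) After a linear change of variables we have $\ell(\varphi)={\rm id}$. Then $\varphi-{\rm id}$ has positive weight, so $\varphi$ is invertible on $E_n$. The invertible elements of ${\rm Exp}_n$ form a Zariski closed submonoid $\Gamma$ of $GL(E_n)$. The chain of closed sets $\Gamma\supset\varphi\Gamma\supset\varphi^2\Gamma\supset\cdots$ stabilizes, so $\varphi^{-1}\in\Gamma$. Now let $n\to\infty$.

(2) The linear vector field $L$ is tangent to the closed submanifold ${\rm Exp}_n(\mathbb R)$, so its flow preserves this submanifold. For rational $\tau$ the flow is rational, since $L$ is nilpotent. ∎

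### 2.3 Models

Consider pairs $(V,D)$ in which $D\in T_{\rm id}$ is odd and $D^2=0$. The Hamiltonian of the pair is $\mathcal H=-D$. The differential of $\mathcal W(V)$ and $\mathcal P(V)$ is $[D,\cdot\,]$, and that of $\mathcal A(V)$ is $D$ modulo $\hbar$.

For a map $\psi$ from $(V,D)$ to $(V',D')$, put $\partial\psi=D'\psi-(-1)^{|\psi|}\psi D$. A *morphism* is an exponential map $\varphi$ with $\partial\varphi=0$. By Section 2.1, an isomorphism of pairs induces isomorphisms of all three differential algebras.

A *model* is a pair together with an action for which $D$ is filtered. It is *minimal* if $\ell(D)=0$. We define *$n$-models* and *$n$-morphisms* by taking filtered maps, and the equations they satisfy, modulo $\equiv_n$.

**Definition 2.3.** An *$n$-homotopy* is a piecewise $C^1$ path $\varphi_\tau$ of real $n$-morphisms, together with a piecewise continuous path of odd filtered $k_\tau\in T_{\varphi_\tau}$, such that
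$$\tfrac{d}{d\tau}\varphi_\tau\equiv_n\partial k_\tau .$$
A *homotopy* of filtered morphisms is a family $(\varphi_\tau,k_\tau)$ which is an $n$-homotopy for every $n$.

We write $[A,B]$ for the set of homotopy classes of rational filtered morphisms, and $[A,B]_n$ for its truncated version. By Lemma 2.1, these classes can be composed.

If $A$ and $B$ are minimal, then $\partial k_\tau$ has positive weight, so $\ell(\varphi_\tau)$ is constant. Lemma 2.2 then gives the following.

**Lemma 2.4.** *A homotopy equivalence of minimal models is a filtered isomorphism. The same holds for $n$-models.* ∎

## 3 Stabilization

For a set $U$ of homogeneous variables, let $S(U)$ be the pair with variables $x_u,y_u$ $(u\in U)$ and
$$|y_u|=|u|=|x_u|+1,\qquad D_S=\sum_u y_u\frac{\partial}{\partial x_u}.$$
If $U$ has an action, we put $a(x_u)=a(y_u)=a(u)$. We write $S^\infty$ for $S(U)$ when $U$ has countably infinitely many elements of each parity.

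Let $i:A\to A\otimes S(U)$ be the inclusion, and let $\pi$ be the morphism which sets $x=y=0$. These are inverse homotopy equivalences. Indeed $\pi i={\rm id}$, and a homotopy from $i\pi$ to the identity is given by
$$\varphi_\tau:(q,x,y)\mapsto(q,\tau x,\tau y),\qquad k_\tau=\hbar^{-1}\sum_u x_up_{y_u}*\varphi_\tau .$$

On normally ordered symbols, $d=[D_S,\cdot\,]$ is the derivation
$$x_u\mapsto y_u,\qquad p_{y_u}\mapsto(-1)^{|x_u|}p_{x_u}.$$
Let $h'$ be the odd derivation $y_u\mapsto x_u$, $p_{x_u}\mapsto(-1)^{|x_u|}p_{y_u}$. Then $\nu=[d,h']$ counts the factors $x,y,p_x,p_y$ in a monomial.

The Weyl algebra of $A\otimes S(U)$ is the sum of the Weyl algebra of $A$, where $\nu=0$, and the part $\mathcal W^\perp$, where $\nu>0$. The operator $h=\nu^{-1}h'$ anticommutes with $[D_A,\cdot\,]$. Hence
$$h\text{ is a continuous }\Lambda\text{-linear contraction of }\mathcal W^\perp,\quad\text{and } h^2=0. \tag{3.1}$$
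When actions are given, $h$ preserves the weight, $a(I)$, $a(J)$ and $|J|$.

The next lemma is a version of the usual minimal model theorem; compare [Ko], [CFL] and [HLV].

**Lemma 3.1.** *Let $(V,D)$ be an $n$-model whose leading part $\delta$ satisfies $\delta^2=0$. Then it is $n$-isomorphic to $A\otimes S(U)$, where $A$ is a minimal $n$-model on a basis of $H(\langle V\rangle,\delta)$, and $U$ is a basis of the image of $\delta$.*

*Proof.* After a linear change of variables, $D=D_S+D'+R$. Here $D'$ and $R$ have positive weight, $\nu D'=0$, and all terms of $R$ have $\nu>0$.

Suppose that $R\not\equiv_n0$, and let $R_w$ be its component of lowest weight $w$. The part of the equation $D^2\equiv_n0$ with weight $w$ and $\nu>0$ is $dR_w\equiv_n0$. So $R_w\equiv_n dZ$ for $Z=hR_w$.

The element $Z\in T_{\rm id}$ is even, filtered and of weight $w>0$. By Lemma 2.2 (2), applied to $L\psi=Z\psi$, the map $\exp Z$ is exponential. Moreover $\exp(Z)D\exp(-Z)=D-dZ$ up to terms of weight greater than $w$. This conjugation raises the lowest weight of $R$. Only finitely many weights occur modulo $\equiv_n$, so finitely many steps remove $R$. ∎

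## 4 Homotopies

### 4.1 Mapping cylinders

Let $A=(V,D)$ and $B=(V',D')$ be models. On maps from $A$ to $B\otimes S(V)$ define
$$\Theta=\hbar^{-1}\sum_{v\in V}x_vp_v,\qquad L\psi=\partial(\Theta*\psi)+\Theta*\partial\psi .$$
The operator $L$ commutes with $\partial$ and does not lower the weight.

The weight zero part $\partial_0$ of $\partial$ comes from linear vector fields, so it is a derivation of $*$. The weight zero part of $L$ is therefore multiplication by
$$\partial_0\Theta=\hbar^{-1}\sum_v y_vp_v+(\text{terms }\hbar^{-1}x_wp_v). \tag{4.1}$$
This raises the degree in $p$, so $L$ is nilpotent on each ${\rm Hom}_n$. For a filtered map $\psi$ from $A$ to $B$ we can thus put
$${\rm Cyl}\,\psi=\exp(L)(i\psi).$$
The same formula makes sense modulo $\equiv_n$. On each monomial the series converges $\mathfrak m$-adically, and its terms do not involve the action. So ${\rm Cyl}\,\psi$ is the same for all actions on $B$ for which it is defined.

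**Lemma 4.1.** *Let $\varphi$ be a filtered exponential map from $A$ to $B$, and let $k\in T_\varphi$ be odd and filtered.*

1. *${\rm Cyl}$ commutes with $\partial$, and $\pi\,{\rm Cyl}\,\varphi=\varphi$.*
2. *${\rm Cyl}\,\varphi$ is exponential, and the $S(V)$-component of its leading part is injective.*
3. *${\rm Cyl}\,k\in T_{{\rm Cyl}\,\varphi}$, and its leading part takes values in $\langle V'\rangle$.*
4. *If $\varphi$ is a morphism, then $\varphi_\tau=\exp(\tau L)(i\varphi)$ and $k_\tau=\Theta*\varphi_\tau$ form a homotopy from $i\varphi$ to ${\rm Cyl}\,\varphi$.*

*Proof.* Statement (1) holds because $\pi(\Theta*\psi)=0$ for all $\psi$, and hence $\pi L=0$.

For even $F\in\mathfrak g$, Lemma 2.1 shows that $P(F)=e^{-F}*\partial e^F$ lies in $\mathfrak g$. Adjoin one more odd variable $\eta$ to $\Lambda$. Then
$$P(F+\eta\Theta)=P(F)-\eta\,e^{-F}*Le^F .$$
Hence $Le^F\in T_{e^F}$, and $\exp(\tau L)$ preserves exponential maps by Lemma 2.2. Applying this over $\Lambda[\eta]$ to the exponential map $\varphi+\eta k$ gives ${\rm Cyl}\,k\in T_{{\rm Cyl}\,\varphi}$.

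In weight zero, ${\rm Cyl}$ is multiplication by $e^{\partial_0\Theta}$. By (4.1), the $y$-component of $\ell({\rm Cyl}\,\varphi)$ is $q_v\mapsto y_v$. Since $k$ has no term free of $p$, we have $\ell({\rm Cyl}\,k)=\ell(ik)$. This proves (2) and (3).

In (4) we have $\partial\varphi_\tau=0$, and so $\frac d{d\tau}\varphi_\tau=L\varphi_\tau=\partial k_\tau$. ∎

### 4.2 Homotopies and automorphisms

Let $A$ be a model, and let $C=C'\otimes C''$ be a product of models with variables $V'$ and $V''$. Write $D$ for the differential of $C$.

Let $\mathfrak a$ be the space of filtered elements of $T_{\rm id}$ on $C$ whose leading part maps $\langle V'\rangle$ into $\langle V''\rangle$ and vanishes on $\langle V''\rangle$. It is a Lie superalgebra stable under $[D,\cdot\,]$. Order the monomials of $E_n$ by weight, and then by the number of factors from $V''$. In this order $\mathfrak a$ acts by strictly triangular matrices. Hence Lemma 2.2 shows that, for odd $Z\in\mathfrak a$,
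$$u_Z=\exp([D,Z])$$
is a filtered automorphism of $C$. The family $(u_{\tau Z},Zu_{\tau Z})$ is a homotopy from the identity to $u_Z$.

We call an $n$-homotopy $(j_\tau,k_\tau)$ from $A$ to $C$ *admissible* if the following hold on the variables of action at most $n$.

- The $\langle V'\rangle$-component of $\ell(j_0)$ is injective.
- Every $\ell(k_\tau)$ takes values in $\langle V''\rangle$.

**Lemma 4.2.**

1. *If rational $n$-morphisms $j$ and $j'$ are joined by an admissible $n$-homotopy, then $j'\equiv_nu_Zj$ for some odd rational $Z\in\mathfrak a$.*
2. *If rational filtered morphisms $j$ and $j'$ are joined by an admissible $n$-homotopy for every $n$, then $j'=u_Zj$ for some odd rational $Z\in\mathfrak a$.*

In (2), no compatibility between the $n$-homotopies is assumed.

*Proof.* (1) We may delete the variables of action greater than $n$. Since $\ell(D)$ preserves $\langle V''\rangle$, the $\langle V'\rangle$-component of $\ell(j_\tau)$ is constant. Choose $U'\subset V'$ spanning a complement of its image, and put $U=U'\sqcup V''$. Let $V$ be the set of variables of $A$, and define
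$$\Psi_\tau=j_\tau*e^{\hbar^{-1}\sum_{u\in U}q_up_u}:\Lambda[V\sqcup U]\longrightarrow\Lambda[V'\sqcup V''].$$
This map restricts to $j_\tau$ on $\Lambda[V]$. Its leading part is bijective and is the identity on $\langle V''\rangle$. By Lemma 2.2 it has an exponential inverse.

Write $k_\tau=G_\tau*j_\tau$, and put
$$Z_\tau=(G_\tau*\Psi_\tau)\,\Psi_\tau^{-1}.$$
By Lemma 2.1, $Z_\tau\in T_{\rm id}$. Its leading part vanishes on $\langle V''\rangle$ and takes values in $\langle V''\rangle$, so $Z_\tau$ is a real element of $\mathfrak a$. Restricting $Z_\tau\Psi_\tau$ to $\Lambda[V]$ gives $Z_\tau j_\tau=k_\tau$. Since $j_\tau$ is a chain map, we obtain
$$\tfrac d{d\tau}j_\tau\equiv_n\partial(Z_\tau j_\tau)\equiv_n[D,Z_\tau]\,j_\tau . \tag{4.2}$$

Let $\mathfrak b_n$ be the space of classes modulo $\equiv_n$ of the elements $[D,Z]$ with $Z\in\mathfrak a$ odd. It is a Lie algebra, because
$$[[D,Z],[D,Z']]=[D,[Z,[D,Z']]].$$
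So $\exp\mathfrak b_n$ is a unipotent algebraic group over $\mathbb Q$. By (4.2), a real point of this group carries $j$ to $j'$.

The elements carrying $j$ to $j'$ therefore form a torsor, defined over $\mathbb Q$, under the stabilizer of $j$. This stabilizer is unipotent. A torsor under a unipotent group over a field of characteristic zero has a rational point [Se, Chapter III, §2.1]. This proves (1).

(2) Let $\Sigma_n\subset\exp\mathfrak b_n$ be the set of rational elements carrying $j$ to $j'$ modulo $\equiv_n$. By (1) it is a nonempty coset of $\exp\mathfrak s_n$, where
$$\mathfrak s_n=\{b\in\mathfrak b_n\ ;\ bj\equiv_n0\}.$$
For $m\ge n$, the image of $\Sigma_m$ in $\Sigma_n$ is a coset of the exponential of the image of $\mathfrak s_m$. The images of the $\mathfrak s_m$ form a decreasing sequence of subspaces of $\mathfrak s_n$, so they stabilize. Hence the images of the $\Sigma_m$ stabilize too, and $\varprojlim\Sigma_n\ne\emptyset$.

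Let $(\exp b_n)$ be an element of this limit. The odd solutions $Z\in\mathfrak a$ of $[D,Z]\equiv_nb_n$, taken modulo $\equiv_n$, form a nonempty finite-dimensional affine space. By the same stabilization argument, the limit of these spaces is nonempty. Any $Z$ in it satisfies $j'=u_Zj$. ∎

### 4.3 Passage to the limit

**Proposition 4.3.** *For any models $A$ and $B$, the map $[A,B]\to\varprojlim_n[A,B]_n$ is bijective.*

*Proof.* Let $V$ be the set of variables of $A$. By Lemma 4.1, ${\rm Cyl}$ turns any $n$-homotopy from $A$ to $B$ into an admissible one, with $C'=S(V)$ and $C''=B$.

Suppose that $\varphi$ and $\varphi'$ are $n$-homotopic for every $n$. Lemma 4.2 (2) gives
$${\rm Cyl}\,\varphi'=u_Z\,{\rm Cyl}\,\varphi . \tag{4.3}$$
Then $\pi u_{\tau Z}{\rm Cyl}\,\varphi$ is a homotopy from $\varphi$ to $\varphi'$. This proves injectivity.

Now let $\varphi_n$ represent an element of the limit. We construct, inductively, representatives $\varphi'_n$ of the same classes with $\varphi'_{n+1}\equiv_n\varphi'_n$. Put $\varphi'_1=\varphi_1$. Given $\varphi'_n$, Lemma 4.2 (1) provides $Z$ with ${\rm Cyl}\,\varphi'_n\equiv_nu_Z{\rm Cyl}\,\varphi_{n+1}$. Put
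$$\varphi'_{n+1}=\pi u_Z{\rm Cyl}\,\varphi_{n+1}.$$
This is $(n+1)$-homotopic to $\varphi_{n+1}$ and reduces to $\varphi'_n$. The limit of the $\varphi'_n$ is the required morphism. ∎

## 5 Stable isomorphisms

For $s>0$, let $sB$ be the model $B$ with its action multiplied by $s$. A morphism $A\to B$ is *bounded* if it is filtered as a map $A\to sB$ for small $s$. Two bounded morphisms are *homotopic* if they are homotopic as filtered morphisms $A\to sB$ for small $s$. A common rescaling of source and target only replaces the relations $\equiv_n$ by a cofinal family. So homotopy classes of bounded morphisms form a category, and we call its isomorphisms *bounded equivalences*.

An *embedding* is a filtered morphism with injective leading part. A composite of embeddings is an embedding. By Lemma 4.1, ${\rm Cyl}\,\varphi$ is an embedding for every filtered morphism $\varphi$.

**Lemma 5.1.** *Let $A=(V,D)$ be a model. Let $B$ and $B'$ be models which differ only in their actions, and assume that the ratio of the two actions is bounded above and away from zero. Let $j:A\to B$ and $j':A\to B'$ be embeddings which are homotopic as bounded morphisms. Then the pair $B\otimes S(V)$ has an automorphism $w$ such that $w\,ij=ij'$.*

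*Proof.* We use three different actions on $B$.

First use the action of $B$. The homotopy of Lemma 4.1 (4) from $ij$ to ${\rm Cyl}\,j$ is admissible with $C'=B$ and $C''=S(V)$. Indeed $j$ is an embedding, and the leading part of $k_\tau$ is $q_v\mapsto x_v$. By Lemma 4.2, an automorphism carries $ij$ to ${\rm Cyl}\,j$.

In the same way, using the action of $B'$, an automorphism carries $ij'$ to ${\rm Cyl}\,j'$.

Finally, $j$ and $j'$ are homotopic as filtered morphisms to $sB$ for small $s$. By (4.3), an automorphism carries ${\rm Cyl}\,j$ to ${\rm Cyl}\,j'$.

The maps ${\rm Cyl}\,j$ and ${\rm Cyl}\,j'$ do not depend on the action used on $B$, and all three automorphisms act on the same pair. Composing them, with the second one inverted, gives $w$. ∎

**Theorem 5.2.** *For every bounded equivalence $f:A\to B$ there is an isomorphism of pairs*
$$U:A\otimes S^\infty\longrightarrow B\otimes S^\infty\qquad\text{with}\qquad\pi Ui=f .$$

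*Proof.* We construct models $A_m=(V_m,D_m)$ and embeddings $j_m:A_m\to A_{m+1}$ which are bounded equivalences. At the same time we construct products $S_m$ of cancelling pairs and isomorphisms of pairs
$$w_m:A_m\otimes S_m\to A_{m+2},\qquad w_mi=j_{m+1}j_m . \tag{5.1}$$

Put $A_0=A$, $A_1=sB\otimes S(V_0)$ for small $s$, and $j_0={\rm Cyl}\,f$. This embedding is homotopic to $if$, so it is a bounded equivalence.

Suppose that $j_m$ is given. Choose a homotopy inverse $g$, and $s$ such that $g:A_{m+1}\to sA_m$ is filtered. Consider the two embeddings
$$i:A_m\to A_m\otimes S(V_{m+1}),\qquad({\rm Cyl}\,g)\,j_m:A_m\to sA_m\otimes S(V_{m+1}).$$
They are homotopic as bounded morphisms, because $({\rm Cyl}\,g)j_m\simeq igj_m\simeq i$. Put
$$S_m=S(V_{m+1})\otimes S(V_m),\qquad A_{m+2}=sA_m\otimes S_m,\qquad j_{m+1}=i\,{\rm Cyl}\,g .$$
Then $j_{m+1}$ is an embedding and a bounded equivalence, and Lemma 5.1 provides $w_m$.

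Next define pairs $B_m$ and isomorphisms $\theta_m:B_m\to A_m$. For $m=0,1$ put $B_m=A_m$ and $\theta_m={\rm id}$. Then put
$$B_{m+2}=B_m\otimes S_m,\qquad\theta_{m+2}=w_m(\theta_m\otimes1).$$
Let $\rho_m=\theta_{m+1}^{-1}j_m\theta_m:B_m\to B_{m+1}$. By (5.1),
$$\rho_{m+1}\rho_m=\theta_{m+2}^{-1}w_mi\,\theta_m=i .$$
It follows that $\rho_{m+2}i=\rho_{m+2}\rho_{m+1}\rho_m=i\rho_m$. Hence the maps $\rho_m$ with even and with odd index define mutually inverse chain maps between the unions
$$A_0\otimes S_0\otimes S_2\otimes\cdots\qquad\text{and}\qquad A_1\otimes S_1\otimes S_3\otimes\cdots .$$
On any finite set of variables each of these maps agrees with some $\rho_m$, so both are exponential. The first restricts to ${\rm Cyl}\,f$ on $A_0$.

Tensor with the identity of $S^\infty$ and renumber the cancelling pairs. We obtain $U$, and $\pi Ui=\pi\,{\rm Cyl}\,f=f$. ∎

## 6 Construction of the algebras

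### 6.1 The truncated theory

We consider triples $(Y,\lambda,K^0)$, where $\lambda$ is a Bott–Morse contact form and $K^0=(\sigma_1,\dots,\sigma_r)$ is a sequence of smooth rational cycles.

An *exact cobordism with cycles* is an exact symplectic cobordism $X$ with cylindrical ends $(Y^\pm,\lambda^\pm)$, together with $r$ rational cycles with closed support which are cylinders over the $\sigma_i^\pm$ on the ends. The primitive of the symplectic form is required to be the standard one on the ends. An *exact deformation* changes the symplectic form by the differential of a one-form supported in the compact part, and the cycles by boundaries of compact chains.

For two forms of one contact structure with $\lambda^-<\lambda^+$ or $\lambda^-=\lambda^+$, let $X(\lambda^-,\lambda^+)$ be the symplectization with these ends and with the cycles $\mathbb R\times\sigma_i$. We write $I=X(\lambda,\lambda)$.

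A *choice* $b$ for $(Y,\lambda,K^0)$ consists of the data used in [Is] to define a truncated Hamiltonian. These are a triangulation of $\overline P$, an almost complex structure, correction terms, and pre-Kuranishi structures and multisections for a finite range of moduli spaces. Choices exist for arbitrarily large ranges. *Sufficiently fine* means that the range exceeds a bound depending on $n$ and on the cobordisms involved.

**Theorem 6.1** (Ishikawa [Is, Sections 6.6, 7.5, 8.3, 9 and 10]). *For every $n$ and all sufficiently fine choices, the following hold.*

1. *A choice $b$ defines an $n$-model $A(b)$. Its variables are the simplices not contained in $\overline P^{\rm bad}$, its action is the period, and its leading part is the simplicial coboundary $\delta$.*
2. *An exact cobordism with cycles defines a class $\Phi_n(X;b^-,b^+)\in[A(b^+),A(b^-)]_n$. It is independent of the choices made on $X$, invariant under exact deformations, and compatible with lowering $n$.*
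3. *$\Phi_n(X^-\#X^+;b^-,b^+)=\Phi_n(X^-;b^-,b^0)\,\Phi_n(X^+;b^0,b^+)$.*
4. *If all forms are multiplied by a constant, the same choices can be used, and only the actions change. For $0<s\le1$, the class $\Phi_n(X(s\lambda,\lambda);b,b)$ is represented by the identity map.*

Here is the translation from the notation of [Is]. In the exact case the Novikov variable does not occur. The generating functions $\mathcal H$, $\mathcal F$ and $\mathcal K$ have nonpositive energy, which means that they are filtered. The operation $\star$ of [Is] is composition, and $\widehat D_X$ is our $\partial$ for $D=\delta-\mathcal H$. The equations proved there are
$$\delta\mathcal H=\mathcal H\circ\mathcal H,\qquad\widehat D_Xe^{\mathcal F}=0,\qquad\tfrac d{d\tau}e^{\mathcal F^\tau}=\widehat D_X(\mathcal K^\tau e^{\mathcal F^\tau}).$$

We delete the terms free of $p$. These involve only $t$ and $\hbar$, so they are central. The second equation at $p=0$ shows that they agree for $\mathcal H^-$ and $\mathcal H^+$, so they cancel from $\widehat D_X$. The third equation at $p=0$ shows that those of $\mathcal F^\tau$ are constant. Hence deleting them preserves the three equations and the composition formula, and changes none of the differentials.

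The equations hold up to a bound on the $t$-degree, the weight and $a(J)$. These truncations and the relations $\equiv_n$ are cofinal in each other. The series $\mathcal H$ has no leading part, because trivial cylinders are excluded from its moduli spaces.

The coefficients of $\mathcal H$ and $\mathcal F$ are weighted counts of zeros of multisections. They are rational when the correction terms are, and the correction terms are obtained by solving linear equations over $\mathbb Q$. The homotopies are real, as Definition 2.3 allows.

### 6.2 Construction of the Hamiltonian

**Definition 6.2.** A *limit model* of $(Y,\lambda,K^0)$ is a minimal model $A$, together with invertible classes $\iota_b\in[A,A(b)]_n$ for all $n$ and all sufficiently fine $b$. We require that these classes are compatible with lowering $n$, and that $\iota_{b'}=\Phi_n(I;b',b)\,\iota_b$.

**Proposition 6.3.** *There is a limit model on the variables $V_\lambda$.*

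*Proof.* Fix one triangulation. For each $n$, take a choice $b_n$ with this triangulation which is sufficiently fine for $n$ and $I$. Lemma 3.1 gives $n$-isomorphisms
$$m_n:A_n\otimes S\to A(b_n),$$
where $A_n=(V_\lambda,D_n)$ is minimal and $S$ is independent of $n$.

By Theorem 6.1 (3) and (4), the class $\phi_n=\Phi_n(I;b_{n+1},b_n)$ is invertible. Let $u_n:A_n\to A_{n+1}$ represent $\pi m_{n+1}^{-1}\phi_nm_ni$. By Lemma 2.4 it is an $n$-isomorphism. Lift $\log u_n$ to a filtered element of $\mathfrak g$ whose leading part is the identity in actions greater than $n$. By Lemma 2.2, this makes $u_n$ a filtered exponential automorphism of $\Lambda[V_\lambda]$.

Put $h_1={\rm id}$ and $h_{n+1}=u_nh_n$. Then
$$h_{n+1}^{-1}D_{n+1}h_{n+1}\equiv_nh_n^{-1}D_nh_n .$$
These operators therefore converge to a filtered $D\in T_{\rm id}$ with $D^2=0$ and $\ell(D)=0$. Let $A=(V_\lambda,D)$.

The map $g_n=m_n(h_n\otimes1)$ is an $n$-isomorphism $A\otimes S\to A(b_n)$. Since $i\pi\simeq{\rm id}$, we have $u_n\otimes1\simeq iu_n\pi\simeq m_{n+1}^{-1}\phi_nm_n$. Hence
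$$\phi_n=[\,g_{n+1}g_n^{-1}\,]\quad\text{in }[A(b_n),A(b_{n+1})]_n . \tag{6.1}$$

Define $\iota_b=\Phi_n(I;b,b_m)\,g_mi$ for any $m\ge n$. By (6.1) and Theorem 6.1 (3), this is independent of $m$ and has the required properties. ∎

We define $\mathcal H_\lambda=-D$. For any sufficiently fine $b$, Lemma 3.1 writes $A(b)$ as a minimal $n$-model times cancelling pairs. The minimal factor is homotopy equivalent to $A$, so it is $n$-isomorphic to $A$. If $\lambda$ is nondegenerate, then $\delta=0$ and there are no pairs. This proves Theorem 1.1 (1), except for its last sentence.

### 6.3 Construction of the potentials

*Proof of Theorem 1.2.* Let $A^\pm$ be limit models of the ends of $X$. For sufficiently fine $b^\pm$, consider
$$\iota_{b^-}^{-1}\,\Phi_n(X;b^-,b^+)\,\iota_{b^+}\in[A^+,A^-]_n .$$
By Theorem 6.1 (3), applied to $I\#X\#I$, this class is independent of $b^\pm$. The classes for different $n$ are compatible. By Proposition 4.3 they come from a unique class $\Phi(X)\in[A^+,A^-]$. We let $e^{\mathcal F_X}$ be a representative.

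Deformation invariance and the identities
$$\Phi(I)={\rm id},\qquad\Phi(X^-\#X^+)=\Phi(X^-)\Phi(X^+)$$
hold to every order by Theorem 6.1. By the injectivity in Proposition 4.3, they hold without truncation. ∎

## 7 Independence

### 7.1 Independence of the choices

*End of the proof of Theorem 1.1 (1).* Let $A$ and $A'$ be two limit models of $(Y,\lambda,K^0)$. By Theorem 1.2, the cobordism $I$ defines inverse homotopy equivalences between them. By Lemma 2.4 they are filtered isomorphic.

Now let the cycles $\sigma_i$ and $\sigma_i'$ be homologous. Join the half cylinders over $\sigma_i$ and $\sigma_i'$ in the symplectization by a chain bounding their difference. This gives a cobordism with cycles, which is a short concordance in the sense of [Is, Section 10]. The opposite chain gives one in the other direction. Both composites differ from $I$ by boundaries of compact chains. So we again obtain a filtered isomorphism. ∎

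### 7.2 Independence of the contact form

*Proof of Theorem 1.1 (2).* Let $A$ be a limit model for $\lambda$. By Theorem 6.1 (4), $sA$ is a limit model for $s\lambda$, with the same choices and the same maps $\iota_b$. For $s\le1$, the class $\Phi(X(s\lambda,\lambda))$ agrees to every order with that of ${\rm id}:A\to sA$. By Proposition 4.3 the two classes are equal. Thus $\Phi(X(s\lambda,\lambda))$ is a bounded equivalence.

Let $\lambda^\pm$ be two Bott–Morse forms for $\xi$. After rescaling we may assume that $\lambda^-<\lambda^+$. For small $s$ we have
$$X(s\lambda^+,\lambda^-)\,\#\,X(\lambda^-,\lambda^+)=X(s\lambda^+,\lambda^+),$$
$$X(\lambda^-,\lambda^+)\,\#\,X(\lambda^+,s^{-1}\lambda^-)=X(\lambda^-,s^{-1}\lambda^-).$$
By Theorem 1.2, the class $\Phi(X(\lambda^-,\lambda^+))$ has a left inverse and a right inverse among homotopy classes of bounded morphisms. It is therefore a bounded equivalence.

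Theorem 5.2 now gives an isomorphism of pairs $A^+\otimes S^\infty\cong A^-\otimes S^\infty$. By Section 2.3 it induces the three required isomorphisms of differential algebras. ∎

**Example 7.1.** Take the standard $S^3$ and $r=0$. For an irrational ellipsoid, all variables are even. After finitely many cancelling pairs are added, the ideal generated by the odd elements of $\mathcal A$, or of $\mathcal P=\mathcal W/\hbar$, is nilpotent.

Now perturb the round contact form by a Morse function on $S^2$ with a saddle point, and then slightly further to make it nondegenerate. The new form has a positive hyperbolic orbit. All its iterates are good and give odd variables, so the corresponding ideals are not nilpotent. Thus Theorem 1.1 (2) fails for all three algebras if only finitely many pairs are allowed.

### 7.3 Comparison of the cohomology groups

*Proof of Theorem 1.1 (3).* We use real coefficients; isomorphisms of pairs extend to them. Let $A\otimes S$ and $g_n$ be as in the proof of Proposition 6.3. By definition [Is, Section 10],
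$$H^*_{\rm SFT}=\varprojlim_{C_2}\varinjlim_\kappa\varprojlim_{C_0,C_1}H^*\bigl(\mathcal W^{\le\kappa}/I^{\le\kappa}_{C_0,C_1,C_2}\bigr).$$
Here $\mathcal W^{\le\kappa}$ is defined by the condition $a(I)-a(J)\le\kappa$. The quotient retains the finitely many monomials with $t$-degree at most $C_0$, weight at most $2C_1$ and $a(J)\le C_2$. For the weight one takes $\mu=2/L_{\min}$, where $L_{\min}$ is the least period. Each term is computed from $A(b_n)$ for large $n$.

The terms computed from two choices are identified as follows. Let $\varphi=e^{\mathcal F}$ be the potential of $I$. The maps $f\mapsto\varphi f$ and $f\mapsto f\varphi$ are quasi-isomorphisms to the corresponding subquotient of $M_\varphi$. The resulting identification depends only on the homotopy class of $\varphi$ [Is, Section 8.3].

By (6.1) we may take $\varphi=g_{n+1}g_n^{-1}$, and the identification is then conjugation by $\varphi$. So conjugation by the $g_n$ identifies the whole system with the one formed from the single Weyl algebra $\mathcal W_0$ of $A\otimes S$.

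Cohomology commutes with inverse limits of finite-dimensional complexes, and with direct limits. Therefore
$$H^*_{\rm SFT}=\varprojlim_CH^*(\mathcal W_0/N_C),$$
where $N_C$ consists of the operators vanishing on all monomials of action at most $C$. The $N_C$ are cofinal among the open subcomplexes.

It remains to show that adding cancelling pairs does not change $\varprojlim_NH^*(\mathcal W/N)$. Let $N$ be an open subcomplex of $\mathcal W^\perp$. By (3.1),
$$N'=\{f\in N\ ;\ hf\in N\}$$
is an open subcomplex stable under $h$. So $\mathcal W^\perp/N'$ is acyclic, and $\mathcal W^\perp$ contributes nothing to the limit.

The same proof modulo $\hbar$ gives the formula for $H^*_{\rm RSFT}$. For contact homology, the identifications of [Is] are induced by $\varphi$ modulo $\hbar$. Only the limits over $C_0$ and $\kappa$ occur, and they give $H^*(\mathcal A)$. ∎

**Corollary 7.2.** *For $r=0$, the $\mathbb Q[[\hbar]]$-module $H^*(\mathbb Q[V_\lambda][[\hbar]],\mathcal H_\lambda)$, together with the class of $1$, is an invariant of $(Y,\xi)$. Hence so is the order of algebraic torsion,*
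$${\rm AT}(Y,\xi)=\inf\{k\ge0\ ;\ [\hbar^k]=0\}.$$
*For an exact cobordism we have ${\rm AT}(Y^-,\xi^-)\le{\rm AT}(Y^+,\xi^+)$.*

*Proof.* Morphisms are $\mathbb Q[[\hbar]]$-linear and fix $1$, so they extend to the $\hbar$-adic completions and preserve the elements $\hbar^k$. The contraction (3.1), restricted to symbols free of $p$, also extends. It shows that cancelling pairs do not change this cohomology. Now apply the isomorphism of pairs from Section 7.2, and Theorem 1.2. ∎
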